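\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\eps}{\epsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\title{Jets, interpolation determinants, and a uniform Malle bound for function fields}
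\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the number of extensions of a global function field with given Galois group and bounded discriminant. The bound has Malle's exponent, holds over every finite field, and involves a single absolute constant, so that the group, the degree and the base curve may all vary with the discriminant. For a fixed group and base field it reads $X^{a(G)}\exp(O(\log X/\log\log X))$. Its joint dependence on the discriminant and the base curve is best possible. The proof applies the product formula to an interpolation determinant in the higher derivatives of algebraic functions.
\end{abstract}

\section{Introduction}

Let $K$ be the function field of a curve over a finite field, and let $G$ be a transitive subgroup of $S_m$, with $m\ge2$. Write $N_G(K,X)$ for the number of isomorphism classes of separable degree-$m$ extensions $L/K$ with Galois group $G$ whose discriminant has norm at most $X$. The \emph{index} $\ind(g)$ of a permutation is $m$ minus its number of cycles, and $a(G)$ is the reciprocal of the smallest index of a nontrivial element of $G$. For function fields, the weak form of Malle's conjecture is the following statement.

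\begin{conj}[\cite{Malle}]
If $|G|$ is prime to the characteristic of $K$, then for each $\eps>0$ and all large $X$,
\[ X^{a(G)}\ll_{K,G} N_G(K,X)\ll_{K,G,\eps}X^{a(G)+\eps}. \]
\end{conj}

Asymptotic formulas are known for special groups, such as abelian groups \cite{Wright} and $S_m$ with $m\le5$ \cite{BSW}. For general $G$, Ellenberg, Tran and Westerland \cite{ETW} proved that
\begin{equation}\label{etw}
N_G(\F_q(t),X)\le C(G)\,X^{a(G)}(\log X)^{e(G)}
\end{equation}
when $q$ is prime to $|G|$ and exceeds a constant $Q(G)$. Under hypotheses of the same kind, Landesman and Levy \cite{LL1,LL2} found the order of magnitude, Santens \cite{Santens} found the leading constant for balanced heights, and Ma \cite{Ma} obtained explicit error exponents in several families. These arguments go through the homology of Hurwitz spaces. They need $q$ to be large in terms of $G$, because Deligne's bounds must overcome Betti numbers of exponential size. For arbitrary $q$ prime to $|G|$, counting generators of tame fundamental groups gives only the exponent $a(G)(1+\log_q|G|)$.

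Our aim is a bound in which nothing is held fixed. Put $k=\F_q$ and $F=k(t)$, and present $K$ as a separable extension of $F$ of degree $\gamma$. For a finite separable extension $E'/E$ of function fields over $k$, let $\dd(E'/E)$ be the degree over $k$ of its discriminant divisor, so that the discriminant has norm $q^{\dd(E'/E)}$.\footnote{We include all places. The place $\infty$ is omitted in \cite{ETW}, which changes a tame discriminant by a factor of at most $q^{m-1}$.} Set
\begin{equation}\label{nh}
n=2m\gamma+m\,\dd(K/F)+\log_qX,\qquad h=\frac{n}{m\gamma}\ge2 .
\end{equation}
Thus $q^n$ bounds the discriminant of $L/F$, and $q^h$ bounds its root discriminant.

\begin{thm}\label{main}
There is an absolute constant $C$ such that the following hold for every $q$, every $K$, every $m\ge2$ and every $X\ge1$.
\begin{enumerate}
\item For each transitive $G\le S_m$, the number of tamely ramified extensions counted by $N_G(K,X)$ is at most
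\[ X^{a(G)}\,m^{Cn/\log_qh}. \]
If $q$ is prime to $|G|$, this is a bound for $N_G(K,X)$ itself.
\item The number of all separable degree-$m$ extensions of $K$ with discriminant of norm at most $X$, wild ones included, is at most $X\,m^{Cn/\log_qh}$.
\end{enumerate}
\end{thm}

For fixed $K$ and $G$, the second factor is $\exp(O(\log X/\log\log X))$. In general it is $(q^n)^{o(1)}$ whenever $\log m=o(\log h)$, however large the degree $\gamma$ of the base field may be. Even the case $X=1$ has content. It says that the arithmetic fundamental group of a curve of genus $g$ with a separable map of degree $\gamma$ to the line has at most $(m!)^{O((g+\gamma)/\log_q(2+g/\gamma))}$ open subgroups of index $m$, for all $m$ at once. The exponent given by geometric generators is of size $2g$.

Theorem \ref{main} comes from a bound for one discriminant at a time. Say that $L/K$ and $L'/K$ have \emph{the same ramification} if $L\otimes_KK_w^{\nr}\cong L'\otimes_KK_w^{\nr}$ for every place $w$. Here $K_w^{\nr}$ is the maximal unramified extension of the completion.

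\begin{thm}\label{fibre}
There is an absolute constant $C$ with the following property. Let $\LL$ be a set of pairwise nonisomorphic separable extensions of $K$ of degree $m\ge2$, all with the same ramification. Let $r=m\gamma$, and let $h\ge2$ satisfy $\dd(L/F)\le rh$ for $L\in\LL$. Then
\[ \#\LL\le m^{Crh/\log_qh}. \]
\end{thm}

The shape of this bound is the one asked for by Brumer and Silverman \cite{BS} for torsion in class groups of number fields; here it holds for arbitrary Galois groups. In both theorems the quantity $n/\log_qh=rh/\log_qh$ has the correct order. Proposition \ref{sharp} attains it with $m$ fixed and with $h$ and $\gamma$ both arbitrarily large.

For fixed $K$ and general $G$, we do not reach the power of $\log X$ in \eqref{etw}. We do reach it, for all $q$, for the following groups.

\begin{thm}\label{nilp}
Suppose that $q$ is prime to $|G|$ and that the nontrivial elements of smallest index generate a nilpotent subgroup $N$ of $G$. Then $N_G(K,X)\ll_{K,G}X^{a(G)}(\log X)^{|N|-1}$ for $X\ge2$.
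\end{thm}

\subsection{Sketch of proof: geometry of numbers}

After passing to a subfamily of $\LL$, we may view all the rings of integers $\OO_L$ as lattices in one algebra $\A$ over $k((1/t))$, with a common fundamental domain $\Lambda$. Two of these lattices rarely come close to each other. Otherwise the traces of products of small elements would agree, and the fields would be isomorphic. (Such traces were used to identify number fields by Ellenberg and Venkatesh \cite{EV}.) Hence, if $\LL$ is large, some translate of $t^{-j}\Lambda$ contains $q^{rj}$ well-separated elements of the various $\OO_L$. The task is to rule this out for $j$ a large multiple of $h\log m/\log h$.

\subsection{Sketch of proof: jets and determinants}

To each of these elements we attach the first $J$ Hasse derivatives of all its conjugates. We form an interpolation determinant from polynomials in these derivatives, giving the $l$th derivative weight $l+\kappa$, where $\kappa=\lceil\log m\rceil$. The closeness of the elements makes the determinant small at infinity, by an amount proportional to $j\sum_{l<J}1/(l+\kappa)$. There is a loss at the ramified places, because the fields disagree about which conjugates collide there. This loss is bounded independently of $J$. The divergence of the harmonic series therefore supplies the factor $\log h$.

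Several of the ingredients have a history. The weights are those of Green and Griffiths \cite{GG}, and the role of the harmonic series, with its probabilistic interpretation, is central to work of Demailly \cite{Dem}. Derivatives on which no conditions are imposed were recently used as interpolation variables by Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ} and by Jeronimo \cite{Jer}, in order to list-decode Reed--Solomon codes. Determinants of this general kind go back to Bombieri and Pila \cite{BP}, and laws of large numbers for filtrations appear in Faltings and W\"ustholz \cite{FW}.

\subsection{Further questions}

The statement one would most like is \eqref{etw}, with the correct power of $\log X$, for every $G$ and every $q$ prime to $|G|$. Since Theorem \ref{fibre} is sharp, a proof would have to average over the discriminant in an essential way. We prove no lower bound for general $G$; such a bound would solve the inverse Galois problem for $G$ over $K$. We also do not know whether the base $m$ in Theorem \ref{main} can be replaced by an absolute constant.

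\section{Lattices of weighted polynomials}

This section is linear algebra over a valued field. We fix positive integers $r,J,\kappa$ and put $M=rJ$.

\subsection{Polynomials on a jet space}

For a field $\Omega$, let $\JJ=(\Omega[\eta]/\eta^J)^r$. We identify $\JJ$ with $\Omega^M$, the coordinate $y_{i,l}$ being the coefficient of $\eta^l$ in the $i$th component. Give $y_{i,l}$ weight $l+\kappa$. Let $\PP_W$ be the span of the monomials $y^\alpha$ of weight $\wt(\alpha)\le W$, and put
\[ \rho=\dim\PP_W,\qquad \bar W=W/(M+1). \]
Sums over $\alpha$ run over these $\rho$ monomials, and $|\alpha|$ denotes the ordinary degree.

We will let $W\to\infty$ with everything else fixed. The points $x(\alpha)$ with coordinates
\[ x_0=1-\wt(\alpha)/W,\qquad x_{i,l}=(l+\kappa)\alpha_{i,l}/W \]
then equidistribute in the standard $M$-simplex. In particular,
\begin{equation}\label{mean}
\sum_\alpha\alpha_{i,l}=\rho\bar W\Big(\frac1{l+\kappa}+o(1)\Big).
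\end{equation}

\begin{defn}
An affine automorphism of $\JJ$ is \emph{triangular} if its linear part preserves every $\eta^l\JJ$. A \emph{frame} is a triangular map of the form $f(y)=z+Yy$, with $z\in\JJ$ and $Y\in\GL_r(\Omega[\eta]/\eta^J)$.
\end{defn}

Composition with a triangular map preserves $\PP_W$.

\begin{lem}\label{detframe}
For a frame $f(y)=z+Yy$, the operator $Q\mapsto Q\circ f$ on $\PP_W$ has determinant $(\det Y(0))^{\sum_\alpha|\alpha|/r}$.
\end{lem}

\begin{proof}
Translations, and matrices congruent to $1$ modulo $\eta$, change a monomial by terms of lower weight. They therefore act with determinant $1$. On constant matrices the determinant is an algebraic character of $\GL_r$, hence a power of $\det$. Scalar matrices identify the power.
\end{proof}

\subsection{Boxes and their defect}

Now let $\Omega$ be algebraically closed, with a valuation $v$ onto $\Q$ and valuation ring $\OO$. For $c\in\Q$, the symbol $\pi^c$ denotes an element of valuation $c$. A \emph{lattice} is the $\OO$-span of a basis. By the elementary divisor theorem, any two lattices have bases consisting of proportional vectors. Thus finite intersections of lattices are lattices. For a lattice $\EE\subset\PP_W$, let $v(\EE)$ be the valuation of the determinant of a basis of $\EE$ with respect to the monomials.

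A \emph{box} is a set $B=f(\OO^M)$ with $f$ triangular. Put
\[ \EE(B)=\{Q\in\PP_W: Q(B)\subset\OO\}. \]
The residue field is infinite, so this is the lattice of those $Q$ for which $Q\circ f$ has integral coefficients.

\begin{defn}
A finite family of boxes $(B_p)$ is \emph{balanced} if, for each $W$, the number $v(\EE(B_p))$ is independent of $p$. Its \emph{defect} is then
\[ \df(B_p)=\limsup_{W\to\infty}\frac{v\big(\bigcap_p\EE(B_p)\big)-v(\EE(B_1))}{\rho\bar W}. \]
\end{defn}

The defect does not increase on passing to a subfamily. It is unchanged when one permutation of the $r$ components is applied to all the boxes. The next lemma controls it under rescaling, with a bound that does not involve $J$.

\begin{lem}\label{step}
Let $f_1,\dots,f_A$ be frames, let $u_{i,l},s,a_i\in\Q$, and put
\[ B_p=f_p\Big(\prod_{i,l}\pi^{u_{i,l}}\OO\Big),\qquad B'_p=f_p\Big(\prod_{i,l}\pi^{u_{i,l}+s(l+\kappa)+a_i}\OO\Big). \]
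Let $T>0$ and $b\ge1$. Assume that $|s|\le T$, that $|a_i|\le\kappa T$, that at most $b$ of the $a_i$ are nonzero, and that $\log A\le b\kappa$. If $(B_p)$ is balanced, then so is $(B'_p)$, and
\[ \df(B'_p)\le\df(B_p)+4Tb\kappa. \]
\end{lem}

\begin{proof}
Suitable multiples $Q_{p,\alpha}$ of the polynomials $y^\alpha\circ f_p^{-1}$ form a basis of $\EE(B_p)$. The $\pi^{e(\alpha)}Q_{p,\alpha}$ then form a basis of $\EE(B'_p)$, where
\[ e(\alpha)=-s\wt(\alpha)-\sum_{i,l}a_i\alpha_{i,l}. \]
So $(B'_p)$ is balanced. Choose a basis $R_1,\dots,R_\rho$ of $\EE=\bigcap_p\EE(B_p)$ such that $\EE'=\bigcap_p\EE(B'_p)$ has a basis $\pi^{e_\nu}R_\nu$. We must bound $\sum_\nu e_\nu-\sum_\alpha e(\alpha)$.

For $c\in\Q$, let $U$ be the intersection over $p$ of the spans of $\{Q_{p,\alpha}:e(\alpha)\le c\}$. Then $\pi^c(U\cap\EE)\subset\EE'$. Hence $U$ meets the span of $\{R_\nu:e_\nu>c\}$ only in $0$. Comparing dimensions gives
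\[ \#\{\nu:e_\nu>c\}\le A\cdot\#\{\alpha:e(\alpha)>c\}. \]
It follows that $\sum_\nu\exp(\lambda e_\nu/\bar W)\le A\sum_\alpha\exp(\lambda e(\alpha)/\bar W)$ for every $\lambda>0$. Let $\bar e$ be the mean of the $e(\alpha)$. By Jensen's inequality,
\begin{equation}\label{jensen}
\frac{\sum_\nu e_\nu-\sum_\alpha e(\alpha)}{\rho\bar W}\le\frac1\lambda\Big(\log A+\log\frac1\rho\sum_\alpha\exp\frac{\lambda(e(\alpha)-\bar e)}{\bar W}\Big).
\end{equation}

Up to an additive constant, $e(\alpha)/\bar W$ equals $(M+1)\sum_\mu c_\mu x_\mu(\alpha)$, where $c_0=s$ and $c_{i,l}=-a_i/(l+\kappa)$. We have $|c_\mu|\le T$. Since $\sum_{l\ge0}(l+\kappa)^{-2}\le2/\kappa$, we also have $\sum c_\mu^2\le T^2(1+2b\kappa)$.

Take $\lambda=1/(2T)$, and let $X_\mu$ be $M+1$ independent exponential random variables of mean $1$. The vector $x=X/\sum_\mu X_\mu$ is uniform on the simplex and independent of $\sum_\mu X_\mu$, so $\mathbb E[X\mid x]=(M+1)x$. By the conditional Jensen inequality, the limit of the average over $\alpha$ in \eqref{jensen} is at most
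\[ \mathbb E\exp\Big(\lambda\sum_\mu c_\mu(X_\mu-1)\Big)=\prod_\mu\frac{\exp(-\lambda c_\mu)}{1-\lambda c_\mu}\le\exp\Big(\lambda^2\sum_\mu c_\mu^2\Big)\le\exp(b\kappa). \]
The limit of the right side of \eqref{jensen} is therefore at most $2T\cdot2b\kappa$.
\end{proof}

\subsection{Permuted boxes}

\begin{defn}
An invertible matrix $Y$ over $\Omega[\eta]/\eta^J$ has \emph{depth} $\delta\in\Q_{\ge0}$ if $Y(0)$ and $\pi^\delta Y(0)^{-1}$ have entries in $\OO$, and $Y(\eta)Y(0)^{-1}$ has entries in $\OO[\eta/\pi^{2\delta}]$.
\end{defn}

\begin{prop}\label{chain}
Let $Y\in\GL_r(\Omega[\eta]/\eta^J)$ be block diagonal, with blocks $Y_\nu$ of size $r_\nu$ and depth $\delta_\nu$. Assume that for each $\nu$ either $\delta_\nu\ge1/2$, or $\delta_\nu=0$ and $Y_\nu=(1)$. Partition $\{1,\dots,r\}$ into parts of size $m$, where $\log m\le\kappa$, and let $\Pi$ be the group of permutation matrices preserving each part. Then
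\[ \df\,(PY\OO^M)_{P\in\Pi}\le32\,\kappa\sum_\nu r_\nu\delta_\nu. \]
\end{prop}

\begin{proof}
We introduce the blocks one dyadic range of depths at a time. For $s\ge0$ put $R_s=\bigoplus_{l<J}\pi^{-s(l+\kappa)}\OO\eta^l$, which is a module over $\OO[\eta/\pi^s]$. Define
\[ B_P(s)=P\prod_\nu C_\nu(s),\qquad C_\nu(s)=\begin{cases}Y_\nu R_s^{r_\nu}&\text{if }2\delta_\nu>s,\\ R_s^{r_\nu}&\text{otherwise.}\end{cases} \]
These families are balanced, because $P$ permutes the monomials. We have $B_P(0)=PY\OO^M$. Put $b(s)=\sum_{2\delta_\nu>s}r_\nu$. If $b(s)=0$, then $B_P(s)$ is independent of $P$ and the defect is zero.

Let $s<s'$ be consecutive terms of the sequence $0,1,2,4,8,\dots$, with $b(s)>0$. Consider a block with $s<2\delta_\nu\le s'$. The matrix $U=Y_\nu(\eta)Y_\nu(0)^{-1}$ is invertible over $\OO[\eta/\pi^{s'}]$. Write $Y_\nu(0)=g\,\mathrm{diag}(\pi^{a_i})\,g'$, with $g,g'\in\GL_{r_\nu}(\OO)$ and $0\le a_i\le\delta_\nu$. Then
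\[ C_\nu(s')=Ug\,R_{s'}^{r_\nu},\qquad C_\nu(s)=Ug\,\mathrm{diag}(\pi^{a_i})R_s^{r_\nu}. \]
For any other block, $C_\nu(s')$ and $C_\nu(s)$ are the images of $R_{s'}^{r_\nu}$ and $R_s^{r_\nu}$ under a single matrix.

The pair $(B_P(s'),B_P(s))$ depends only on where $P$ sends the $b(s)$ indices belonging to blocks with $2\delta_\nu>s$. It thus takes at most $m^{b(s)}$ values. Apply Lemma \ref{step} with $T=s'$, $b=b(s)$, and $s'-s$ in place of $s$. The defect grows by at most $4s'b(s)\kappa$ in passing from $s'$ to $s$. For each $\nu$, the sum of $s'$ over the steps with $s<2\delta_\nu$ is at most $8\delta_\nu$. Summing over the steps gives the result.
\end{proof}

\section{Interpolation on trees}

Here we show that a large set of power series allows polynomials to be interpolated using derivatives of comparatively low order.

\begin{defn}
Let $S\subset k^R$ and $I\subset\{1,\dots,R\}$. For $a\in k$, let $S_a$ be the set of tails $(x_2,\dots,x_R)$ of the elements of $S$ with $x_1=a$. We define recursively what it means for $S$ to \emph{branch on $I$}. If $R=0$, it means that $S$ is nonempty. Otherwise, we require $S_a$ to branch on $I\setminus\{1\}$ for at least one value of $a$, and for at least two values if $1\in I$.
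\end{defn}

The first lemma is a form of the Sauer--Shelah lemma; compare the order shattering of \cite{ARS}.

\begin{lem}\label{sauer}
If $\#S\ge q^{R/100}$, then $S$ branches on a set $I$ with $\#I\ge R/2000$.
\end{lem}

\begin{proof}
We claim that $\#S\le\sum_I(q-1)^{\#I}$, summed over the sets on which $S$ branches. Apply induction to the $S_a$. Suppose that exactly $\nu$ of them branch on a given $I\subset\{2,\dots,R\}$. Then $S$ branches on $I$ if $\nu\ge1$, and also on $I\cup\{1\}$ if $\nu\ge2$. Since $\nu\le1+(q-1)$, the claim follows.

With $c=1/2000$ and $R>0$, the sets with $\#I\le cR$ contribute at most $(\mathrm e/c)^{cR}q^{cR}\le q^{14cR}<q^{R/100}$.
\end{proof}

For $x\in k^M$, let $\partial_x^\beta Q$ be the coefficient of $y^\beta$ in $Q(x+y)$. We order the coordinates $(i,l)$ first by $l$ and then by $i$.

\begin{lem}\label{interp}
Suppose that $S\subset k^M$ branches on $I$. Then there are points $x_\alpha\in S$ and multi-indices $\beta_\alpha$, one for each monomial $y^\alpha$ of $\PP_W$, such that the $\partial_{x_\alpha}^{\beta_\alpha}$ form a basis of the dual of $\PP_W$ and
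\begin{equation}\label{saving}
|\alpha|-|\beta_\alpha|\ge\frac12\sum_{(i,l)\in I}\alpha_{i,l}.
\end{equation}
\end{lem}

\begin{proof}
Number the coordinates $1,\dots,M$. Order exponents lexicographically, with the last coordinate the most significant. By induction on the number of coordinates, we construct a linear combination $\lambda_\alpha$ of functionals $\partial_x^\beta$, with $x\in S$ and $\beta$ satisfying \eqref{saving}, such that
\[ \lambda_\alpha(y^\alpha)=1,\qquad\lambda_\alpha(y^{\alpha'})=0\quad\text{for }\alpha'<\alpha. \]

Whenever $S_a$ branches on $I\setminus\{1\}$, let $\lambda^a$ be the functional attached to $S_a$ and $(\alpha_2,\dots,\alpha_M)$. If $1\notin I$, choose one such $a$ and take $\lambda_\alpha=\partial_a^{\alpha_1}\otimes\lambda^a$. If $1\in I$, choose two such values $a\ne a'$. Consider the functional which sends a polynomial in $y_1$ to the coefficient of $y_1^{\alpha_1}$ in its remainder modulo
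\[ (y_1-a)^{\lceil(\alpha_1+1)/2\rceil}(y_1-a')^{\lfloor(\alpha_1+1)/2\rfloor}. \]
It can be written as $\mu_a+\mu_{a'}$, where the two terms are combinations of derivatives of order at most $\alpha_1/2$ at $a$ and at $a'$. It kills the powers of $y_1$ below $y_1^{\alpha_1}$ and sends $y_1^{\alpha_1}$ to $1$. Thus $\lambda_\alpha=\mu_a\otimes\lambda^a+\mu_{a'}\otimes\lambda^{a'}$ has the required properties.

The matrix $(\lambda_\alpha(y^{\alpha'}))$ has determinant $1$. Expand this determinant multilinearly in the rows and choose a nonzero term.
\end{proof}

Below we identify $(k[[\pi]]/\pi^c)^r$ with $k^{rc}$ by taking coefficients, again ordered first by the power of $\pi$.

\begin{prop}\label{window}
Let $j\ge100$, $J=\lfloor j/100\rfloor$ and $\Theta=\sum_{l<J}1/(l+\kappa)$. Suppose that $S\subset k[[\pi]]^r$ has at least $q^{rj}$ residues modulo $\pi^{100j}$. Then there are $\phi_0\in k[\pi]^r$ and $d\ge0$ such that the reduction modulo $\pi^J$ of
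\[ S'=\{\phi\in k[[\pi]]^r:\phi_0+\pi^d\phi\in S\} \]
branches on a set $I$ with $\sum_{(i,l)\in I}1/(l+\kappa)\ge r\Theta/4000$.
\end{prop}

\begin{proof}
By Lemma \ref{sauer}, the reduction of $S$ modulo $\pi^{100j}$ branches on a set $I_0$ with $\#I_0\ge rj/20$. At least $3rj/100$ elements $(i,l)$ of $I_0$ satisfy $J\le l<100j-J$. Each of them contributes $\Theta$ to
\[ \sum_{d=0}^{100j-J}\ \sum_{\substack{(i,l)\in I_0\\ d\le l<d+J}}\frac1{l-d+\kappa}. \]
So some inner sum is at least $3r\Theta/10^4$. For this $d$, follow the recursive definition of branching through the first $rd$ coordinates, and let $\phi_0$ record the values chosen. The remaining tails branch on the rest of $I_0$. Deleting final coordinates preserves branching on those that remain.
\end{proof}

\section{Geometry of numbers for a family of fields}\label{geom}

Let $\LL$, $m$, $r$ and $h$ be as in Theorem \ref{fibre}, with $\LL$ nonempty. Rounding up, we may assume that $h$ is an integer. Put $F_\infty=k((1/t))$ and $\OO_\infty=k[[1/t]]$, and let $\OO_L$ be the integral closure of $k[t]$ in $L$.

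\subsection{A common fundamental domain}

At each of the at most $\gamma$ places $w$ of $K$ above $\infty$, the algebra $L\otimes_KK_w$ is determined by the action of inertia on $m$ letters, which is fixed, and by the image of a Frobenius element in $S_m$. So the $K\otimes_FF_\infty$-algebras $L\otimes_FF_\infty$ fall into at most $(m!)^\gamma\le m^r$ isomorphism classes.

Restrict to the most popular class, and identify each $L\otimes_FF_\infty$ in it with one algebra $\A$. Let $\OO_\A$ be the integral closure of $\OO_\infty$ in $\A$, and fix an $\OO_\infty$-basis $e_1,\dots,e_r$ of $\OO_\A$. We have
\begin{equation}\label{rr}
\OO_L\cap t^{-1}\OO_\A=0,\qquad\OO_L+t^{h-1}\OO_\A=\A.
\end{equation}
The first equality holds because a nonzero function without poles has no zeros. For the second, the quotient of $\A$ by the left side is $H^1$ of a line bundle of degree $(h-1)r$ on the curve with function field $L$. This degree exceeds the canonical degree $\dd(L/F)-2r$.

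\begin{lem}\label{reduced}
For each such $L$ there are integers $c_1,\dots,c_r\in[0,h]$ for which $\Lambda=\bigoplus_it^{c_i-1}\OO_\infty e_i$ satisfies $\A=\OO_L\oplus\Lambda$. Moreover, $\OO_L$ has a $k[t]$-basis $\mathbf x_L$ which is also an $\OO_\infty$-basis of $t\Lambda$.
\end{lem}

\begin{proof}
Expand elements of $\A$ as series in the terms $t^ce_i$, ordered first by $c$ and then by $i$. Let $c_i$ be the least $c$ for which $t^ce_i$ is the leading term of an element of $\OO_L$. By \eqref{rr}, it exists and lies in $[0,h]$. The leading terms of $\OO_L$ are then exactly the $t^ce_i$ with $c\ge c_i$, and division with remainder gives $\A=\OO_L\oplus\Lambda$.

Let $x_i$ be the $\OO_L$-component of $t^{c_i}e_i$. The $x_i$ form an $\OO_\infty$-basis of $t\Lambda$. Hence $\A=\big(\bigoplus k[t]x_i\big)\oplus\Lambda$, which forces $\OO_L=\bigoplus k[t]x_i$.
\end{proof}

Restrict further to the most popular tuple $(c_i)$. A field of degree $r$ over $F$ admits at most $r$ embeddings of $K$ over $F$. So, losing one more factor of $r$, we may assume that the fields are pairwise nonisomorphic over $F$. We obtain a subfamily $\LL_0$, with a common $\A$ and $\Lambda$, such that
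\begin{equation}\label{pigeon}
\#\LL\le r\,m^r(h+1)^r\,\#\LL_0 .
\end{equation}
For $a\ge h$ put $V_L(a)=\OO_L\cap t^a\OO_\A$. Then $t^a\OO_\A=V_L(a)\oplus\Lambda$, and so $\dim_kV_L(a)\ge r(a+1-h)$.

\subsection{Separation and clustering}

\begin{lem}\label{collide}
Let $L\ne L'$ lie in $\LL_0$. Let $u\ge1$ be an integer, and put $a=4\max(h,u)$ and $H=8a$. Then
\[ V_0=V_L(H)\cap(\OO_{L'}+t^{-u}\Lambda) \]
has codimension at least $ru/28$ in $V_L(H)$.
\end{lem}

\begin{proof}
Put $b=\lceil6a/u\rceil\le7a/u$ and
\[ Z=\{w\in V_L(a):t^{iu}w\in V_0\text{ for }0\le i<b\}. \]
The codimension of $Z$ in $V_L(a)$ is at most $b$ times that of $V_0$ in $V_L(H)$. It is therefore enough to show that $Z$ has codimension at least $ra/4$.

Write $\{w\}$ for the projection of $w\in\A$ to $\Lambda$ along $\OO_{L'}$. If $\{w\}\in t^{-u}\Lambda$, then $\{t^uw\}=t^u\{w\}$. By induction, every $w\in Z$ satisfies
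\[ \{w\}\in t^{-bu}\Lambda\subset t^{-5a-1}\OO_\A. \]
Put $w'=w-\{w\}\in\OO_{L'}$. A product of at most six elements $w\in Z$ differs from the product of the corresponding $w'$ by an element of $t^{-1}\OO_\A$. The traces of the two products from $\A$ to $F_\infty$ both lie in $k[t]$, so they are equal.

Let $U$ be the $F$-span of $Z$, and suppose that $\dim_FU>r/2$. Then the products of two elements of $Z$ span $L$. Otherwise some $\xi\ne0$ would make $\xi U$ orthogonal to $U$ under the trace form, which is impossible for reasons of dimension. Choose a basis $x_1,\dots,x_r$ of $L$ among these products, and let $x_i'\in L'$ be the corresponding products. We have
\[ \Tr(x_ix_j)=\Tr(x_i'x_j'),\qquad\Tr(x_ix_jx_l)=\Tr(x_i'x_j'x_l'). \]
Thus the $x_i'$ form a basis of $L'$ with the same multiplication table as the $x_i$. This contradicts the choice of $\LL_0$.

Hence $\dim_FU\le r/2$. Let $U_\infty$ be the $F_\infty$-span of $U$. By \eqref{rr}, $Z$ injects into $(U_\infty\cap t^a\OO_\A)/(U_\infty\cap t^{-1}\OO_\A)$, so $\dim_kZ\le(a+1)r/2$. Its codimension in $V_L(a)$ is at least $r((a+1)/2-h)\ge ra/4$.
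\end{proof}

\begin{prop}\label{cluster}
Let $j\ge1$ and $H=32\max(h,101j)$. If $\#\LL_0\ge2q^{2rj}$, there are $w_0\in t^H\OO_\A$ and a set
\[ S\subset(w_0+t^{-j}\Lambda)\cap\bigcup_{L\in\LL_0}\OO_L \]
of $q^{rj}$ elements which are distinct modulo $t^{-101j}\Lambda$.
\end{prop}

\begin{proof}
Take $2q^{2rj}$ of the fields. The image of each $V_L(H)$ in $t^H\OO_\A/t^{-101j}\Lambda$ has $\nu=[t^H\OO_\A:\Lambda]$ elements. By Lemma \ref{collide}, two of these images share at most $\nu q^{-3rj}$ elements.Their union therefore has at least $2\nu q^{2rj}(1-q^{-rj})\ge\nu q^{2rj}$ elements. These are distributed among the $\nu q^{rj}$ cosets of $t^{-j}\Lambda$ in $t^H\OO_\A$.
\end{proof}

\section{Bounding the number of extensions with given ramification}

We keep the notation of Section \ref{geom}, and put $\kappa=\lceil\log m\rceil$.

\subsection{Jets of algebraic functions}

For a place $v$ of $F$, let $\Omega_v$ be an algebraic closure of $F_v$, with valuation normalized so that $v(F_v^\times)=\Z$. We write $\OO$ for its valuation ring, and $\OO_v^{\nr}$ for that of $F_v^{\nr}$.

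The $k$-algebra homomorphism $\tau:F\to F[\eta]/\eta^J$ with $\tau(t)=t+\eta$ extends to each $F_v$ by continuity. By Hensel's lemma it then extends uniquely to every separable algebraic extension of $F$ or $F_v$, subject to $\tau\equiv\mathrm{id}\pmod\eta$. The uniqueness shows that $\tau$ commutes with embeddings. It carries $\OO_v^{\nr}$ into $\OO[\eta]/\eta^J$. This includes $v=\infty$, where we take $\pi=1/t$ and have $\tau(\pi)=\pi/(1+\pi\eta)$.

\begin{lem}\label{vander}
Let $E/F_v^{\nr}$ be a separable extension of degree $e\ge2$ whose different has valuation $\delta$. Let $z_1,\dots,z_e\in\Omega_v$ be the conjugates of a uniformizer. Then $\delta\ge1/2$, and the matrix $Y=(\tau(z_i)^c)_{1\le i\le e,\ 0\le c<e}$ has depth $\delta$.
\end{lem}

\begin{proof}
Let $f$ be the Eisenstein polynomial with roots $z_i$, and put $\xi=f'(z_i)$. Then $v(\xi)=\delta\ge(e-1)/e$. Lagrange interpolation shows that $\pi^\delta Y(0)^{-1}$ is integral.

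Write $\eta=\xi^2\eta'$ and $\tau(z_i)=z_i+\xi Z$, so that $Z\equiv0\pmod{\eta'}$. Apply $\tau$ to the equation $f(z_i)=0$ and divide by $\xi^2$. The result has the form
\[ Z+Z^2g_1(Z)+\eta'g_2(Z,\eta')=0, \]
where $g_1$ and $g_2$ have coefficients in $\OO$. Comparing successive powers of $\eta'$ gives $Z\in\eta'\OO[\eta']$. Hence $Y(\eta)-Y(0)$ has entries in $\pi^\delta\OO[\eta/\pi^{2\delta}]$. Multiplying by $Y(0)^{-1}$ finishes the proof.
\end{proof}

Let $\sigma_1,\dots,\sigma_r:\A\to\Omega_\infty$ be the $F_\infty$-algebra homomorphisms. Restriction to $K$ partitions them into parts of size $m$. Let $\Pi$ be the group of permutations preserving each part. For $x\in\A$ put
\[ \jet(x)=(\tau(\sigma_ix))_{1\le i\le r}\in\JJ. \]
For a basis $\mathbf x$ of $\A$, let $Y(\mathbf x)$ be the matrix whose columns are the jets of its members. It is invertible because $\A$ is \'etale, and $Y(\mathbf xg)=Y(\mathbf x)\tau(g)$ for a change of basis $g$.

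\subsection{The determinant inequality}

\begin{prop}\label{ineq}
Let $j\ge100$ and $H\ge h$ be integers, and let $J$ and $\Theta$ be as in Proposition \ref{window}. If $w_0$ and $S$ satisfy the conclusion of Proposition \ref{cluster}, then
\[ \frac{(j+1)\Theta}{8000}\le32\kappa h+8H+4(j+1). \]
\end{prop}

\begin{proof}
For each $w\in S$ choose $L\in\LL_0$ with $w\in\OO_L$, and form the frame
\[ f_w(y)=\jet(w)+Y(\mathbf x_L)y. \]
These frames are defined over a finite Galois extension $F'\subset\Omega_\infty$ of $F$ which contains the conjugates of the chosen fields. Let $\lambda_{w,\beta}(Q)$ be the coefficient of $y^\beta$ in $Q\circ f_w$.

\medskip\noindent\emph{Step 1: a nonzero determinant.}
The elements $\varepsilon_i=\pi^{j+1-c_i}e_i$ form a basis $\boldsymbol\varepsilon$ of $t^{-j}\Lambda$. Use it to regard $S-w_0$ as a subset of $k[[\pi]]^r$, and apply Proposition \ref{window}. We obtain $d$, $S'$, $I$ and an element $w_1\in\A$ such that
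\[ w(\phi):=w_1+\pi^d\sum_i\phi_i\varepsilon_i\in S\qquad\text{for all }\phi\in S'. \]

The element $\zeta=\tau(\pi)-\pi$ generates the ideal $(\eta)$ of $\Omega_\infty[\eta]/\eta^J$. Hence
\[ g(y)=\jet(w_1)+Y(\pi^d\boldsymbol\varepsilon)\Big(\sum_ly_{i,l}\zeta^l\Big)_{1\le i\le r} \]
is triangular. Let $\hat\phi\in k[[\pi]]^M$ be the vector whose $(i,l)$ entry is the $l$th Hasse derivative of $\phi_i$ with respect to $\pi$. Taylor's formula gives $g(\hat\phi)=\jet(w(\phi))$. The reduction of $\hat\phi$ modulo $\pi$ is the vector of coefficients of $\phi$ modulo $\pi^J$.

Lemma \ref{interp} now provides $\phi_\alpha\in S'$ and $\beta_\alpha$ satisfying \eqref{saving} for which the determinant of the functionals $\partial_{\hat\phi_\alpha}^{\beta_\alpha}$ on the monomials of $\PP_W$ is nonzero modulo $\pi$. Since $g$ is triangular, the functionals $Q\mapsto\partial_{\hat\phi_\alpha}^{\beta_\alpha}(Q\circ g)$ also form a basis of the dual of $\PP_W$.

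Put $w_\alpha=w(\phi_\alpha)$. The maps $y\mapsto g(\hat\phi_\alpha+y)$ and $f_{w_\alpha}$ agree at $0$, so they differ by a linear substitution. Thus the $\alpha$th functional is a combination of the $\lambda_{w_\alpha,\beta}$ with $|\beta|=|\beta_\alpha|$. Expanding once more, and changing the $\beta_\alpha$ without changing their degrees, we obtain
\[ \Delta=\det\big(\lambda_{w_\alpha,\beta_\alpha}(y^{\alpha'})\big)_{\alpha,\alpha'}\in F'^\times. \]
By \eqref{mean}, \eqref{saving} and the choice of $I$,
\begin{equation}\label{gain}
\sum_\alpha(|\alpha|-|\beta_\alpha|)\ge\rho\bar W\Big(\frac{r\Theta}{8000}+o(1)\Big).
\end{equation}

\medskip\noindent\emph{Step 2: the finite places.}
Fix a finite place $v$ and an $F$-embedding $\iota:F'\to\Omega_v$. Put $B_w=(\iota f_w)(\OO^M)$. As $w$ is a $k[t]$-combination of $\mathbf x_L$, we have $B_w=\iota Y(\mathbf x_L)\OO^M$.

The fields have the same ramification, so we may identify all the $K\otimes_FF_v^{\nr}$-algebras $L\otimes_FF_v^{\nr}$ with one product of fields $\prod_\nu E_\nu$. For each $L$, the maps $\iota\sigma_i$ enumerate the homomorphisms from this product to $\Omega_v$. Since $\iota\sigma_i|_K$ does not depend on $L$, any two enumerations differ by an element of $\Pi$.

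The box $B_w$ is unchanged if $\mathbf x_L$ is replaced by another $\OO_v^{\nr}$-basis of the ring of integers of $\prod E_\nu$. Choose the powers of a uniformizer in each factor. By Lemma \ref{vander}, after one renumbering of the components, the boxes $B_w$ all belong to a single family of the kind in Proposition \ref{chain}. For this family, $\sum r_\nu\delta_\nu$ is the exponent $\dd_v$ of $v$ in the discriminant of $L/F$. Therefore
\[ \df(B_w)\le32\kappa\,\dd_v. \]
If $\dd_v=0$, all the boxes coincide. Each $\iota\lambda_{w,\beta}$ is integral on $\EE_\iota=\bigcap_w\EE(B_w)$, so
\begin{equation}\label{fin}
v(\iota\Delta)+v(\EE_\iota)\ge0.
\end{equation}

\medskip\noindent\emph{Step 3: the infinite place.}
Now let $v=\infty$, let $\iota:F'\to\Omega_\infty$ be any $F$-embedding, and put $B_w=(\iota f_w)(\pi^{j+1}\OO^M)$. On $L$, the maps $\iota\sigma_i$ are a permutation of the $\sigma_i$. As in Step 2, these permutations $P$ lie in a single coset of $\Pi$. Both $\pi^{j+1}\mathbf x_L$ and $\boldsymbol\varepsilon$ are bases of $t^{-j}\Lambda$, and this lattice contains $w-w_0$. So, with $\mathbf e=(e_1,\dots,e_r)$,
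\[ B_w=P\Big(\jet(w_0)+Y(\mathbf e)\,\mathrm{diag}(\pi^{j+1-c_i})\,\OO^M\Big). \]

Let $P$ run over the coset, which has at most $m^r$ elements. The family $PY(\mathbf e)\OO^M$ has defect at most $32\kappa\,\dd_\infty$, as in Step 2. We apply Lemma \ref{step} twice, with $s=0$ and $b=r$. First, with $T=H/\kappa$, we pass to the boxes
\[ PY(\mathbf e)\pi^{-H}\OO^M=P\big(\jet(w_0)+Y(\mathbf e)\pi^{-H}\OO^M\big), \]
where the equality holds because $w_0\in t^H\OO_\A$. Then, with $T=(H+j+1)/\kappa$, we shrink these about their new centres to obtain the boxes above. This gives
\[ \df(B_w)\le32\kappa\,\dd_\infty+4rH+4r(H+j+1). \]
On $\EE_\iota=\bigcap_w\EE(B_w)$, the values of $\iota\lambda_{w,\beta}$ have valuation at least $-(j+1)|\beta|$. Hence
\begin{equation}\label{inf}
v(\iota\Delta)+v(\EE_\iota)\ge-(j+1)\sum_\alpha|\beta_\alpha|.
\end{equation}

\medskip\noindent\emph{Step 4: the product formula.}
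Average \eqref{fin} and \eqref{inf} over $\iota$, multiply by $\deg v$, and sum over $v$. The terms $v(\iota\Delta)$ contribute zero. Fix one $w\in S$. By Lemma \ref{detframe} and the product formula for $\det Y(\mathbf x_L)(0)$, the terms $v(\EE(B_w))$ contribute $-(j+1)\sum_\alpha|\alpha|$.

The differences $v(\EE_\iota)-v(\EE(B_w))$ vanish outside a finite set of places independent of $W$, and they are controlled by the defects. We conclude that
\[ (j+1)\sum_\alpha(|\alpha|-|\beta_\alpha|)\le\rho\bar W\big(32\kappa\,\dd(L/F)+8rH+4r(j+1)+o(1)\big). \]
Compare this with \eqref{gain}, use $\dd(L/F)\le rh$, and let $W\to\infty$.
\end{proof}

\subsection{The proof of Theorem \ref{fibre}}

Propositions \ref{cluster} and \ref{ineq} give an absolute constant $C_1\ge1$ such that, for $j\ge100$,
\[ \#\LL_0\ge2q^{2rj}\quad\Longrightarrow\quad j\Theta\le C_1(\kappa h+j). \]
Put $C_2=200\exp(C_1)$ and $j=\lceil C_2\kappa h/\log h\rceil$. Since $J\ge j/200$ and $h/\log h\ge\sqrt h$,
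\[ \Theta\ge\log(J/\kappa)\ge C_1+\tfrac12\log h. \]
Thus $j\Theta\ge C_1j+C_2\kappa h/2>C_1(\kappa h+j)$, and so $\#\LL_0<2q^{2rj}$. By \eqref{pigeon},
\[ \log_q\#\LL\ll r\log m+r\log h+rj\ll\frac{rh\log m}{\log h}, \]
with absolute implied constants. This is Theorem \ref{fibre}. \qed

\section{Counting extensions by discriminant}

\subsection{The proof of Theorem \ref{main}}

Let $n$ and $h$ be given by \eqref{nh}, so that $n=rh$. Every field being counted has $\dd(L/F)\le n$. Call a factor \emph{acceptable} if it is at most $m^{O(n/\log_qh)}$, with an absolute implied constant. By Theorem \ref{fibre}, it suffices to bound the number of possible ramification data up to acceptable factors.

Put $s=1+1/h$. We will use the fact that
\[ X^{1/h}\le q^r\qquad\text{and}\qquad\zeta_K(s)\le\zeta_F(s)^\gamma\le(4h)^\gamma \]
are both acceptable.

\begin{proof}[Proof of part 1]
Tame ramification at $w$ is determined by the cycle type of a generator of inertia. The index $i_w$ of this generator is the discriminant exponent. The branch divisor therefore has degree at most $a(G)\log_qX$, and it can be chosen in at most $X^{a(G)s}\zeta_K(s)$ ways.

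Fix the branch divisor. There are at most $2\gamma\sqrt h$ places of degree at most $\frac12\log_qh$, and at most $2^m$ cycle types at each. They contribute the acceptable factor $2^{2r\sqrt h}$.

Over the remaining branch points, $\sum i_w\le y$, where $y=2n/\log_qh$. The positive integers $i_w$ can be chosen in at most $2^y$ ways. The number of cycle types of index $i$ is at most the partition number $p(i)\le2^i$. So these places contribute at most $4^y$, which is also acceptable.
\end{proof}

\begin{proof}[Proof of part 2]
Let $q_w=q^{\deg w}$. We use Bhargava's mass formula \cite{Bha}, which holds for every nonarchimedean local field (see also \cite{Ked}). It states that
\[ \frac1{m!}\sum_{\varphi}q_w^{-c(\varphi)}=\sum_{i=0}^{m-1}P(m,m-i)\,q_w^{-i}. \]
Here $\varphi$ runs over the continuous homomorphisms from the absolute Galois group of $K_w$ to $S_m$, the integer $c(\varphi)$ is the discriminant exponent, and $P(m,m-i)\le p(i)$ is the number of partitions of $m$ into exactly $m-i$ parts.

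Each ramification type that occurs accounts for exactly $m!$ homomorphisms. Indeed, if the image of inertia has centralizer $Z$, then the homomorphism on inertia has $m!/|Z|$ conjugates, and each extends in $|Z|$ ways. The sum of $q_w^{-c}$ over the ramified types is thus at most $\sum_{i\ge1}p(i)q_w^{-i}\le5/q_w$.

It follows that the sum of $q_w^{-sc}$ over all types is at most $1+5q_w^{-s}$. The number of global ramification data with discriminant at most $X$ is therefore at most $X^s\zeta_K(s)^5$.
\end{proof}

\subsection{Sharpness}

The next examples are built from genus theory and class field towers in the standard way. The extensions in them are unramified, so they apply to Theorem \ref{fibre} as well as to Theorem \ref{main}.

\begin{prop}\label{sharp}
Let $\ell$ be a prime dividing $q-1$. There is $c_\ell>0$ such that, for every sufficiently large $d$, there are fields $K$ of arbitrarily large degree $\gamma$ over $F$ with
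\[ \dd(K/F)\le\gamma(q^d+1),\qquad\log N_{\Z/\ell\Z}(K,1)\ge c_\ell\,\gamma\,q^d/d. \]
In particular, $\log N_{\Z/\ell\Z}(K,1)\gg_\ell n/\log_qh$ for these fields.
\end{prop}

\begin{proof}
Write $d_\ell(A)=\dim A/\ell A$. If $E'/E$ is cyclic of degree $\ell$ and ramified at $R$ places, then $d_\ell\Pic(E')\ge R-2$. To see this, let $U$ be the group of unit id\`eles of $E'$. The id\`ele class group of $E$ modulo the norms of $U$ contains $(\Z/\ell\Z)^R$ modulo the cyclic image of the constants. The norm maps $\Pic(E')$ onto a subgroup of index $\ell$ in it.

We also use the Golod--Shafarevich criterion \cite{Schoof}. If $T$ is a nonempty finite set of places of $E$ and $d_\ell(\Pic(E)/\langle T\rangle)\ge2+2\sqrt{\#T+1}$, then $E$ has an infinite unramified pro-$\ell$ extension in which $T$ splits completely.

Put $u=\lfloor q^d/3d\rfloor$ and $u'=\lfloor u/2\ell\rfloor$. Let $f_1$ and $f_2$ be coprime products of $u$ and $u'$ distinct irreducible polynomials of degree $d$, respectively. Let $E=F(f_1^{1/\ell})$, and let $T$ consist of its places dividing $f_2$. Then $\#T\le u/2$ and $d_\ell(\Pic(E)/\langle T\rangle)\ge u/2-2$, so the criterion applies for large $d$.

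Let $E'$ be any finite layer of the resulting tower, and put $K=E'(f_2^{1/\ell})$. Then $K/F$ is tame and ramified only over $\infty$ and the zeros of $f_1f_2$, which gives the bound on $\dd(K/F)$. The extension $K/E'$ is ramified at no fewer than $u'[E':E]=u'\gamma/\ell^2$ places. So $d_\ell\Pic(K)\ge u'\gamma/\ell^2-2$, and class field theory supplies the required unramified cyclic extensions. Finally, with $m=\ell$ and $X=1$, we have $h\le q^d+3$ and $n=\ell\gamma h$.
\end{proof}

\subsection{The proof of Theorem \ref{nilp}}

The deduction follows the inductive method used for number fields in \cite{KW,ALOWW}. Fix $K$ and $G$. For a reduced divisor $D$, let $\omega(D)$ be its number of places, and let $\Gamma_D$ be the Galois group of the maximal extension of $K$ unramified outside $D$. For a fixed finite group $B$ of order prime to $q$,
\begin{equation}\label{hom}
\#\mathrm{Hom}(\Gamma_D,B)\ll_\eps q^{\eps\deg D}.
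\end{equation}
Indeed, each homomorphism cuts out a tame Galois extension of degree at most $|B|$ whose discriminant has degree $O(\deg D)$, and each such extension arises boundedly often. There are $O(|B|^{\omega(D)})$ possible ramification data, and $\omega(D)=o(\deg D)$. Now apply Theorem \ref{fibre}.

Given a surjection $\varphi$ from the absolute Galois group of $K$ to $G$, let $D_0$ be the sum of the places where inertia is not contained in $N$. Let $D_1$ be the sum of the other ramified places. Put $a=a(G)$. Every element outside $N$ has index at least $1/a+1$. So if the discriminant is at most $X$, then
\[ \deg D_1\le a\log_qX-(1+a)\deg D_0. \]

Fix $D_0$ and $D_1$. By \eqref{hom}, there are $O_\eps(q^{\eps\deg D_0})$ choices for $\psi=\varphi\bmod N$. We lift $\psi$ step by step along the upper central series of $N$, whose factors $V$ are $G/N$-modules. At each step the lifts, if any exist, form a torsor under $Z^1(\Gamma_{D_0+D_1},V)$.

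The restrictions of a cocycle to one chosen inertia group at each place of $D_1$ can be specified in at most $|V|^{\omega(D_1)}$ ways. The cocycles for which these restrictions vanish give distinct homomorphisms $\Gamma_{D_0}\to V\rtimes G/N$, and these are counted by \eqref{hom}. In total there are $O_\eps(|N|^{\omega(D_1)}q^{\eps\deg D_0})$ choices for $\varphi$.

Comparison with $\zeta_K^{|N|}$ gives $\sum_{\deg D_1\le y}|N|^{\omega(D_1)}\ll q^y(y+1)^{|N|-1}$. Hence
\[ N_G(K,X)\ll_\eps X^a(\log X)^{|N|-1}\sum_{D_0}q^{(\eps-1-a)\deg D_0}. \]
The last sum converges for $\eps<a$. \qed

\end{document}
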